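\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\di}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbf A}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Uniqueness for measure initial data]{Uniqueness of nonnegative solutions of parabolic $p$-Laplacian equations with a measure as initial datum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonnegative solution of
\[
u_t-\di\left(|Du|^{p-2}Du\right)=0\quad\text{in }\R^N\times(0,T),\qquad p>\frac{2N}{N+1},\quad p\ne2,
\]
is determined by its initial trace. The trace may be a singular measure, and nothing is assumed about the solution at infinity. This supplies the uniqueness part of Widder's theorem for this equation. The proof allows bounded measurable coefficients, depending on $x$ and $t$ in the singular case and on $x$ in the degenerate case. It rests on a local result: if two nonnegative solutions $u$ and $v$ have initial traces $\mu$ and $\nu$, then $(u-v)_+$ has initial trace $(\mu-\nu)_+$.
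\end{abstract}

\maketitle

\section*{Introduction}

In 1944, Widder \cite{W} showed that a nonnegative solution of the heat equation has a measure as its initial value and is determined by that measure. Aronson \cite{Ar} carried this theorem over to linear equations with bounded measurable coefficients, as a consequence of the theory of De Giorgi, Nash, and Moser. For the porous medium equation, the initial trace was constructed by Aronson and Caffarelli \cite{AC}, and uniqueness was proved by Pierre \cite{P} and by Dahlberg and Kenig \cite{DK}. The last two proofs use potentials and duality, and they depend on the linearity of the Laplacian.

For the parabolic $p$-Laplacian equation
\begin{equation}\label{model}
u_t-\di\left(|Du|^{p-2}Du\right)=0,
\end{equation}
the local theory is well developed. Bounded solutions are H\"older continuous by the work of DiBenedetto and of Chen and DiBenedetto (see \cite{DB}). Hwang and Lieberman \cite{HL} proved this for degenerate and for singular equations of Orlicz growth, using one time-scaled geometry for both. Harnack inequalities are found in \cite{DGV,Ku,GLL}, and Avelin and Parviainen \cite{AP} have recently characterized the points at which continuous boundary data are attained.

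The analogue of Widder's theorem, however, has been incomplete. DiBenedetto and Herrero \cite{DH1,DH2} (see also Chapters XI and XII of \cite{DB}) showed that every nonnegative solution of \eqref{model} in a strip has an initial trace, and for $p>2N/(N+1)$ they determined which measures occur. Their uniqueness theorems require convergence in $L^1_{\rm loc}$ as $t\to0$. Equality of the traces gives only weak convergence of the difference of two solutions, and each solution concentrates on the singular part of the trace. Kamin and V\'azquez \cite{KV} proved uniqueness for a Dirac mass when $p>2$. As far as we know, uniqueness for a general measure has remained open since these papers.

Here we prove it. We study equations
\begin{equation}\label{eq}
u_t-\di\A(x,t,Du)=0,\qquad p>\frac{2N}{N+1},\quad p\neq2,
\end{equation}
in which $\A$ is measurable in $(x,t)$, $\A(x,t,0)=0$, and
\begin{subequations}\label{str}
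\begin{gather}
(\A(x,t,\xi)-\A(x,t,\xi'))\cdot(\xi-\xi')\ge C_0(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\\
|\A(x,t,\xi)-\A(x,t,\xi')|\le C_1(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|
\end{gather}
\end{subequations}
for $\xi\ne\xi'$ and positive constants $C_0$ and $C_1$. In the degenerate case we also assume that
\begin{equation}\label{hom}
\text{if $p>2$, then $\A=\A(x,\xi)$ and $\A(x,\lambda\xi)=\lambda^{p-1}\A(x,\xi)$ for $\lambda>0$.}
\end{equation}
For example, we may take $\A=a|\xi|^{p-2}\xi$ with $a$ measurable and between two positive constants, where $a=a(x,t)$ if $p<2$ and $a=a(x)$ if $p>2$. Setting $\xi'=0$ in \eqref{str} gives the structure conditions of \cite{HL} with $g(s)=s^{p-1}$.

Let $E\subset\R^N$ be open and put $E_T=E\times(0,T)$. By a solution in $E_T$ we mean a function $u\in C(E_T)$ with $Du\in L^p_{\rm loc}(E_T)$ which satisfies \eqref{eq} in the sense of distributions. A nonnegative function $u$ has the Radon measure $\mu$ as its \emph{initial trace} if
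\[
\lim_{t\to0}\int_E\zeta(x)u(x,t)\,dx=\int_E\zeta\,d\mu\qquad\text{for all }\zeta\in C_c(E).
\]
We prove two theorems about nonnegative solutions $u$ and $v$ with initial traces $\mu$ and $\nu$. Theorem~\ref{T:local} says that $(u-v)_+$ has initial trace $(\mu-\nu)_+$. Theorem~\ref{T:Widder} says that if $E=\R^N$ and $\mu\le\nu$, then $u\le v$; in particular, the trace determines the solution. We do not treat solutions of changing sign, the range $p\le 2N/(N+1)$, or general Orlicz growth, and we do not know whether \eqref{hom} is needed.

The method is as follows. The function $(u-v)_+$ satisfies a conservation law up to a nonnegative defect measure, which is finite down to $t=0$. We blow up at a typical point of the trace, so that the defect disappears. Compactness comes from the H\"older estimate, which is indifferent to the change of the coefficients under scaling. The removal of a defect measure by blow-up is the method of Vasseur \cite{Va} for traces of solutions of conservation laws. If the first theorem were false, the two limit functions would cross each other without any dissipation. The strong comparison principle that would forbid this is not available, and the main work is to replace it. For singular equations we use a logarithmic estimate in the manner of Moser \cite{Mo}, with the solution itself as a cutoff function. For degenerate equations we compare $u$ with the whole family $\lambda v(x,\lambda^{p-2}t)$, which B\'enilan and Crandall \cite{BC} used to estimate time derivatives. We show that the value of $\lambda$ at which the limit functions meet depends neither on $t$ nor on $x$.

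Section~\ref{S1} contains the notation and the defect measure. In Section~\ref{S2} we state two lemmata and deduce the theorems. The lemmata are proved in Section~\ref{S3}. The integral estimates and the known results which they use are collected in Section~\ref{S4}.

\section{Preliminaries}\label{S1}

\subsection{Notation}
\begin{itemize}
\item[(1)] The data are $\{N,p,C_0,C_1\}$. We write $\gamma$ for positive constants determined by the data, and $C$ for constants which may depend on other fixed quantities.
\item[(2)] $B_r(y)$ is the open ball of radius $r$ about $y$, and $B_r=B_r(0)$. We set
\[
\kappa=N(p-2)+p>0\qquad\text{and, if }p>2,\qquad d=\frac{\kappa}{p-2}=N+\frac p{p-2}.
\]
\item[(3)] For a pair of solutions $(u,v)$ we write
\[
w=u-v,\qquad H=|Du|+|Dv|,\qquad \A_u=\A(x,t,Du),\qquad F=\A_u-\A_v,
\]
and $w_\pm=\max\{\pm w,0\}$. Then
\begin{equation}\label{F}
F\cdot Dw\ge C_0H^{p-2}|Dw|^2,\qquad |F|\le C_1H^{p-2}|Dw|,\qquad |Dw|\le H.
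\end{equation}
Products containing a factor $|Dw|$ are understood to vanish where $H=0$.
\end{itemize}

\subsection{Geometry}
To a height $h>0$ and a radius $r>0$ corresponds the time $h^{2-p}r^p$. If $u$ solves \eqref{eq}, then
\begin{equation}\label{scale}
u^*(x,t)=h^{-1}u(y+rx,\,h^{2-p}r^pt)
\end{equation}
solves an equation of the same form with the same data. If $u$ has initial trace $\mu$, then $u^*$ has initial trace $\mu^*(S)=\mu(y+rS)/(hr^N)$.

When $p>2$, condition \eqref{hom} shows that
\begin{equation}\label{vl}
v_\lambda(x,t)=\lambda v(x,\lambda^{p-2}t),\qquad\lambda>0,
\end{equation}
solves the \emph{same} equation as $v$. This is our only use of \eqref{hom}. The operations \eqref{scale} and \eqref{vl} commute.

\subsection{Useful identities}
If $u$ and $v$ are solutions and $\Theta=\Theta(u,v)$ is a $C^2$ function of them, then
\begin{equation}\label{chain}
\partial_t\Theta=\di(\Theta_u\A_u+\Theta_v\A_v)-\A_u\cdot D\Theta_u-\A_v\cdot D\Theta_v
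\end{equation}
in the sense of distributions. This follows by mollifying the two equations in $(x,t)$. Since $u$ and $v$ are continuous, \eqref{chain} may be integrated between any two positive times. We first record a form of Kato's inequality.

\begin{lemma}\label{L:Kato}
Let $u$ and $v$ be solutions in $E_T$. Then
\[
\D=\D[u,v]=\di\left(\one_{\{w>0\}}F\right)-\partial_tw_+
\]
is a nonnegative Radon measure on $E_T$, and $\D[u,v]=\D[v,u]$. Let $\omega\in C^2(\R)$, let $\Gamma\in C^2([0,\infty))$ with $\Gamma(0)=0$, and let $\zeta\in C^1_c(E)$. Then, for $0<t_1<t_2<T$,
\begin{equation}\label{Kato}
\begin{split}
\Big[\int\zeta\omega\Gamma\,dx\Big]_{t_1}^{t_2}
={}&-\iint_{\{w>0\}}(\omega'\Gamma\A_u+\omega\Gamma'F)\cdot D\zeta
-\iint_{\{w>0\}}\zeta\omega\Gamma''F\cdot Dw\\
&-\iint_{\{w>0\}}\zeta\left(\omega''\Gamma\A_u\cdot Du+\omega'\Gamma'(\A_u\cdot Dw+F\cdot Du)\right)\\
&-\Gamma'(0)\iint\zeta\omega\,d\D.
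\end{split}
\end{equation}
Here $\omega$ is evaluated at $u$, $\Gamma$ is evaluated at $w_+$, and double integrals are taken over $t_1<t<t_2$.
\end{lemma}

\begin{proof}
Let $\beta_\delta$ be smooth and convex, with $\beta_\delta=0$ on $(-\infty,0]$ and $\beta_\delta'=1$ on $[\delta,\infty)$. By \eqref{chain},
\[
0\le\beta_\delta''(w)F\cdot Dw=\di(\beta_\delta'(w)F)-\partial_t\beta_\delta(w)\to\D\qquad\text{as }\delta\to0.
\]
Hence $\D\ge0$, and the convergence holds in the sense of measures. The symmetry follows from $w_t=\di F$, because $F=0$ almost everywhere on $\{w=0\}$. Now apply \eqref{chain} to $\omega(u)\Gamma(\beta_\delta(w))$. The only term containing $\beta_\delta''$ is $\omega(u)\Gamma'(\beta_\delta(w))\beta_\delta''(w)F\cdot Dw$, which tends to $\Gamma'(0)\omega(u)\D$. The other terms converge by dominated convergence. The measure $\D$ charges no time level, since $\int\zeta w_+\,dx$ is continuous in $t$.
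\end{proof}

\begin{lemma}\label{L:trace}
Let $u$ and $v$ be nonnegative solutions in $E_T$ with initial traces $\mu$ and $\nu$. If $K\subset E$ is compact and $T'<T$, then
\begin{equation}\label{finite}
\sup_{0<t<T'}\int_K(u+v)\,dx+\int_0^{T'}\!\!\int_KH^{p-1}\,dx\,dt+\D(K\times(0,T'))<\infty .
\end{equation}
The functions $w_\pm$ have initial traces $\sigma^\pm$, and for $\zeta\in C_c^1(E)$,
\begin{equation}\label{mass}
\int\zeta w_\pm(x,t)\,dx=\int\zeta\,d\sigma^\pm\mp\int_0^t\!\!\int_{\{\pm w>0\}}F\cdot D\zeta-\iint_{E\times(0,t)}\zeta\,d\D .
\end{equation}
Moreover $\sigma^+\le\mu$, $\sigma^-\le\nu$, and $\sigma^+-\sigma^-=\mu-\nu$.
\end{lemma}

\begin{proof}
The first term of \eqref{finite} is finite because the traces exist, and the second is then finite by Proposition~\ref{P:flux}. Take $\omega=1$, $\Gamma(s)=s$, and $\zeta\ge0$ in \eqref{Kato}. This bounds the third term, and we may then let $t_1\to0$ to obtain $\sigma^+$ and \eqref{mass}. For $w_-$ we exchange $u$ and $v$. The last assertions follow from $w_+\le u$, $w_-\le v$, and $w_+-w_-=u-v$.
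\end{proof}

Under \eqref{scale}, the measure $\D$ is divided by $hr^N$, just as the traces are.

\section{The basic results and the proof of uniqueness}\label{S2}

Our first lemma says that $u-v$ cannot hide a positive and a negative mass at the same place as $t\to0$.

\begin{lemma}[Main Lemma]\label{L:main}
Assume \eqref{str} and \eqref{hom}. Let $u$ and $v$ be nonnegative solutions of \eqref{eq} in $E_T$ which have initial traces. Then the initial traces $\sigma^+$ and $\sigma^-$ of $(u-v)_+$ and $(u-v)_-$ are mutually singular.
\end{lemma}

The second lemma excludes any influence from infinity. For the equation \eqref{model} it is due in substance to DiBenedetto and Herrero \cite{DH1,DH2}. Their argument for $p>2$ uses a pointwise gradient bound, which is false for measurable coefficients.

\begin{lemma}[The comparison lemma]\label{L:comp}
Assume \eqref{str}. Let $u$ and $v$ be nonnegative solutions of \eqref{eq} in $\R^N\times(0,T)$ which have initial traces. If $(u-v)_+$ has initial trace zero, then $u\le v$.
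\end{lemma}

Both lemmata are proved in the next section. They give our theorems at once.

\begin{theorem}\label{T:local}
Let $p>2N/(N+1)$, $p\ne2$, and assume \eqref{str} and \eqref{hom}. Let $u$ and $v$ be nonnegative solutions of \eqref{eq} in $E_T$ with initial traces $\mu$ and $\nu$. Then $(u-v)_+$ has initial trace $(\mu-\nu)_+$. In particular, if $\mu=\nu$, then
\[
u(\cdot,t)-v(\cdot,t)\to0\quad\text{in }L^1_{\rm loc}(E)\text{ as }t\to0 .
\]
\end{theorem}

\begin{proof}
By Lemmata~\ref{L:trace} and \ref{L:main}, $\sigma^+-\sigma^-$ is the Jordan decomposition of $\mu-\nu$.
\end{proof}

\begin{theorem}\label{T:Widder}
Let $p>2N/(N+1)$, $p\ne2$, and assume \eqref{str} and \eqref{hom}. Let $u$ and $v$ be nonnegative solutions of \eqref{eq} in $\R^N\times(0,T)$ with initial traces $\mu\le\nu$. Then $u\le v$. In particular, there is at most one nonnegative solution with a given initial trace.
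\end{theorem}

\begin{proof}
By Theorem~\ref{T:local}, $(u-v)_+$ has initial trace zero, so Lemma~\ref{L:comp} applies.
\end{proof}

For the model equation we now have the whole of Widder's theorem.

\begin{corollary}
Consider nonnegative solutions of \eqref{model}.
\begin{enumerate}
\item[(a)] If $2N/(N+1)<p<2$, the initial trace is a bijection from the solutions in $\R^N\times(0,\infty)$ onto the nonnegative Radon measures on $\R^N$.
\item[(b)] If $p>2$, every solution in a strip $\R^N\times(0,T)$ has an initial trace $\mu$ with $\sup_{\rho\ge1}\rho^{-d}\mu(B_\rho)<\infty$. Every nonnegative measure with this growth is the trace of a solution in some strip, and two solutions with the same trace agree wherever both are defined.
\end{enumerate}
\end{corollary}

\begin{proof}
The existence of traces, their growth, and the existence of solutions are proved in \cite{DH2} for (a) and in \cite{DH1} for (b). Uniqueness is Theorem~\ref{T:Widder}.
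\end{proof}

\section{Proof of the Main Lemma and the comparison lemma}\label{S3}

We prove the Main Lemma by contradiction, in five steps. Suppose that $\sigma^+$ and $\sigma^-$ are not mutually singular on some open ball $B\Subset E$. Fix a ball $B'$ with $B\Subset B'\Subset E$ and a function $\eta\in C^\infty_c(B')$ with $0\le\eta\le1$ and $\eta=1$ on $B$. Let $m$ be the restriction to $B'$ of the sum of the traces of $u$ and $v$, and put $J=[\frac12,2]$. After decreasing $T$, we may assume that \eqref{finite} holds with $K=\overline{B'}$ and $T'=T$ for the pair $(u,v)$ and, if $p>2$, for the pairs $(u,v_\lambda)$ with $\lambda\in J$.

\subsection{The choice of a point}
We consider the following countable list of measures on $B'\times(0,T)$: the measure $\D[u,v]$; if $p>2$, the measures $\D[u,v_\lambda]$ with rational $\lambda\in J$; and
\[
\mathcal E=\eta\left(\frac{|Du|^p}{(1+u)^2}+\frac{|Dv|^p}{(1+v)^2}\right)dx\,dt.
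\]
They are all finite, the last by Proposition~\ref{P:wlog}(a).

For singular equations we need one more family. Let $\phi$ and $\ell_\epsilon$ be the functions in \eqref{phil}, and for $j=1,2,\dots$ put
\[
\epsilon_j=e^{-j^3},\qquad\chi_j(s)=j^{-3}\ell_{\epsilon_j}(s_+).
\]
Then $0\le\chi_j\le1$ and $\chi_j(s)\to\one_{\{s>0\}}$ as $j\to\infty$. With $\delta_j=\delta(\epsilon_j)$ from Proposition~\ref{P:wlog}(b), we define measures on $\R^N$ by
\begin{equation}\label{pi}
\pi_h(S)=\sum_{j=1}^\infty j\int_0^{\delta_j}\!\!\int_S\eta\,h\,\phi(u/h)\,H^{p-2}\,|D\chi_j(w/h)|^2\,dx\,dt .
\end{equation}
That proposition gives $\pi_h(\R^N)\le C\sum j^{-2}$, with $C$ independent of $h>0$.

We claim that there is a point $x_0\in B$ with the following properties, in which $\bar B_r$ stands for the closed ball of radius $r$ about $x_0$.
\begin{itemize}
\item[(i)] The limits $f_\pm=\lim_{r\to0}\sigma^\pm(\bar B_r)/m(\bar B_r)$ exist and are both positive.
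\item[(ii)] The limit $\Delta=\lim_{r\to0}m(\bar B_r)/|B_r|$ exists in $(0,\infty]$.
\item[(iii)] For each measure $\mathcal M$ in the list,
\[
\lim_{j\to\infty}\lim_{r\to0}\frac{\mathcal M(\bar B_r\times(0,1/j))}{m(\bar B_r)}=0.
\]
\item[(iv)] If $p<2$, there are a number $L$ and integers $h_k\to\infty$ such that $\pi_{h_k}(\bar B_r)\le L\,m(\bar B_r)$ for all $k$ and all $r>0$.
\end{itemize}
We use Proposition~\ref{P:diff}. Since $\sigma^\pm\le m$ on $B$, property (i) holds on a subset of $B$ of positive $m$-measure. Property (ii) holds $m$-almost everywhere. The inner limit in (iii) exists $m$-almost everywhere and decreases with $j$, and its integral with respect to $m$ is at most $\mathcal M(B'\times(0,1/j))$, which tends to zero. So (iii) holds $m$-almost everywhere. Finally, for each $L$, a point at which (iv) fails belongs to the set
\[
\Big\{x:\ \sup_{r>0}\frac{\pi_h(\bar B_r(x))}{m(\bar B_r(x))}>L\Big\}
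\]
for all large integers $h$. These sets have $m$-measure at most $C/L$, so (iv) holds $m$-almost everywhere by Fatou's lemma. The claim follows. From now on $x_0=0$.

\subsection{The blow-up}
Fix $r_0>0$ with $\bar B_{r_0}\subset B$. If $\Delta<\infty$, we take $r_0$ so small that $m(\bar B_r)\le2\Delta|B_r|$ for $r\le r_0$, and we put $h_k=\Delta$ and $r_k=1/k$. If $\Delta=\infty$, we take $h_k$ from (iv) when $p<2$ and $h_k=k$ when $p>2$, and we put
\[
r_k=\sup\{r\le r_0:\ m(\bar B_r)\ge h_k|B_r|\}.
\]
Then $r_k\to0$, and $m(\bar B_{r_k})=h_k|B_{r_k}|$ for large $k$. In all cases
\[
T_k:=h_k^{2-p}r_k^p\to0 .
\]
For $p>2$ this is clear, and for $p<2$ it follows from $T_k=(h_kr_k^N)^{2-p}r_k^\kappa$, since $h_kr_k^N$ is bounded.

Let $u_k,v_k,w_k,m_k,\sigma_k^\pm$ be obtained from $u,v,w,m,\sigma^\pm$ by the scaling \eqref{scale} with $(y,h,r)=(0,h_k,r_k)$, and put $H_k=|Du_k|+|Dv_k|$. With $R_k=r_0/r_k$ we have
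\begin{equation}\label{mk}
m_k(\bar B_R)\le2|B_R|\quad\text{for }1\le R\le R_k,\qquad \sigma^\pm_k(\bar B_1)\to f_\pm|B_1| .
\end{equation}
By (iii) and \eqref{mk}, for all $R,S>0$ and each $\mathcal M$ in the list,
\begin{equation}\label{vanish}
\frac{\mathcal M(\bar B_{Rr_k}\times(0,ST_k))}{h_kr_k^N}\to0\qquad\text{as }k\to\infty.
\end{equation}
In particular, the rescaled defect measures tend to zero on bounded sets.

Next we show that, for all $R,S>0$ and all large $k$,
\begin{equation}\label{L1}
\sup_{0<t<S}\int_{B_R}(u_k+v_k)\,dx\le C(R,S).
\end{equation}
For $p<2$ this follows from \eqref{mk} and Proposition~\ref{P:L1}, applied to the pairs $(u_k,0)$ and $(v_k,0)$. For $p>2$ we argue by induction from large radii to small ones. Choose $M>0$ so small that $M^{p-2}S\le1$, and $\rho_0\ge1$ so large that $2|B_{2\rho}|\le\frac12M\rho^d$ for $\rho\ge\rho_0$. Consider the statement
\begin{equation}\label{ind}
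\sup_{0<t<S}\int_{B_\rho}u_k\,dx\le M\rho^d .
\end{equation}
For $\rho=R_k$ the left side is at most $C/(h_kr_k^N)\le CR_k^N$. Since $d>N$, \eqref{ind} holds for $\rho=R_k$ when $k$ is large. Suppose that it holds for the radius $4\rho$, where $\rho_0\le\rho\le R_k/4$. Testing the equation with a cutoff function supported in $B_{2\rho}$, and using \eqref{mk} and \eqref{fluxs}, we obtain
\[
\sup_{0<t<S}\int_{B_\rho}u_k\,dx\le\tfrac12M\rho^d+\gamma M\rho^d(M^{p-2}S)^\theta .
\]
If $M$ was chosen so that also $\gamma(M^{p-2}S)^\theta\le\frac12$, this is \eqref{ind}. Hence \eqref{ind} holds for all radii $4^{-i}R_k\ge\rho_0$. The same argument applies to $v_k$, and \eqref{L1} follows.

By \eqref{L1} and Proposition~\ref{P:Holder}, we may pass to a subsequence such that
\[
u_k\to U,\qquad v_k\to V\qquad\text{locally uniformly in }\R^N\times(0,\infty),
\]
and such that $H_k$ is bounded in $L^p$ on each compact subset. We put $W=U-V$. We shall not need an equation for $U$ or $V$.

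Now write \eqref{mass} for $w_k$, with a function $0\le\zeta\le1$ equal to $1$ on $\bar B_1$ and supported in $B_2$. Proposition~\ref{P:flux}, \eqref{mk}, and \eqref{vanish} give
\[
\int_{B_2}W_\pm(x,t)\,dx\ge f_\pm|B_1|-Ct^\theta\qquad\text{for }0<t\le1 .
\]
Hence there are positive numbers $c_0$ and $t_0$ such that
\begin{equation}\label{both}
\int_{B_2}W_+(x,t)\,dx>c_0\quad\text{and}\quad\int_{B_2}W_-(x,t)\,dx>c_0\qquad\text{for }0<t\le t_0.
\end{equation}
It is this property that we shall contradict.

Since $U\ge W_+$ and $V\ge W_-$, we may apply Proposition~\ref{P:WH} to $u_k$ and $v_k$ with any $t_1\le t_0$, any $r\ge2$, and any $\alpha\le c_0r^{-N}$. As $\alpha$ varies, the waiting time $\vartheta\alpha^{2-p}r^p$ covers an interval $(0,Cr^\kappa]$ if $p<2$, and an interval $[Cr^\kappa,\infty)$ if $p>2$. Therefore
\begin{align}
&U>0\ \text{ in }\R^N\times(0,\infty)&&\text{if }p<2,\label{pos1}\\
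&V>0\ \text{ in }\bar B_2\times[S_0,\infty)\text{ for some }S_0&&\text{if }p>2.\label{pos2}
\end{align}

\subsection{Points of finite density}
Suppose that $\Delta<\infty$, and let $Q$ be a compact subset of $\R^N\times(0,\infty)$. Here $h_k=\Delta$ is fixed and $u_k$ and $v_k$ are uniformly bounded on $Q$. Thus, for suitable $R$ and $S$,
\[
\iint_QH_k^p\le Cr_k^{-N}\,\mathcal E(\bar B_{Rr_k}\times(0,ST_k))\to0
\]
by \eqref{vanish}. So $W$ is independent of $x$, which contradicts \eqref{both}. We may therefore assume that $\Delta=\infty$.

\subsection{Proof of the Main Lemma for singular equations}
Let $p<2$, and let $Q$ be a compact cylinder in $\R^N\times(0,\infty)$, contained in $B_R\times(0,S)$ with $R\ge1$. Fix $j$, and take $k$ so large that $ST_k<\delta_j$. When we change variables in the $j$th term of \eqref{pi} with $h=h_k$, the factor $h_kr_k^N$ comes out. So (iv) and \eqref{mk} give
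\[
j\iint_Q\phi(u_k)H_k^{p-2}|D\chi_j(w_k)|^2\le L\,m_k(\bar B_R)\le2L|B_R| .
\]
By \eqref{pos1}, $\phi(u_k)$ has a positive lower bound on $Q$, uniformly for large $k$. H\"older's inequality now yields
\[
\iint_Q|D\chi_j(w_k)|^p\le\Big(\iint_QH_k^{p-2}|D\chi_j(w_k)|^2\Big)^{\frac p2}\Big(\iint_QH_k^p\Big)^{\frac{2-p}2}\le Cj^{-p/2},
\]
with $C$ independent of $j$ and $k$. We let $k\to\infty$ and then $j\to\infty$. Since $\chi_j(W)\to\one_{\{W>0\}}$ boundedly, the spatial gradient of $\one_{\{W>0\}}$ vanishes in the sense of distributions. Hence, for almost every $t$, the set $\{x: W(x,t)>0\}$ is either null or of full measure. This contradicts \eqref{both}.\qed

\subsection{Proof of the Main Lemma for degenerate equations}
Let $p>2$. For $\lambda\in J$ put $W^\lambda=U-V_\lambda$, so that $W^1=W$. If $\lambda$ is rational, we apply Proposition~\ref{P:log} to the pair $(u_k,(v_k)_\lambda)$ and let $k\to\infty$. The defect term disappears by \eqref{vanish}, and the gradient term is weakly lower semicontinuous. Thus, for $\zeta\in C_c^1(\R^N)$, $0<t_1<t_2$, and $\epsilon>0$,
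\begin{equation}\label{limlog}
\frac{C_0}2\int_{t_1}^{t_2}\!\!\int\zeta^2\frac{|DW^\lambda_+|^p}{(W^\lambda_++\epsilon)^2}\le\Big[\int\zeta^2\log\Big(1+\frac{W^\lambda_+}\epsilon\Big)dx\Big]_{t_1}^{t_2}+C,
\end{equation}
where $C$ depends on $\zeta$, $t_1$, and $t_2$, but not on $\epsilon$ or $\lambda$. By lower semicontinuity again, \eqref{limlog} holds for every $\lambda\in J$. It also holds with $W^\lambda_-$ in place of $W^\lambda_+$, because the defect measure is symmetric.

We draw two conclusions. First, we divide \eqref{limlog} by $\log(1/\epsilon)$ and let $\epsilon\to0$, obtaining
\[
\int_{\{\pm W^\lambda(\cdot,t_1)>0\}}\zeta^2\,dx\le\int_{\{\pm W^\lambda(\cdot,t_2)>0\}}\zeta^2\,dx .
\]
Since $W^\lambda$ is continuous and $\zeta$ may have arbitrarily small support, it follows that
\begin{equation}\label{nosign}
\text{for each $x$ and $\lambda$, the function $t\mapsto W^\lambda(x,t)$ does not take both signs.}
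\end{equation}
Second, for $Q=B_2\times(t_1,t_2)$ and $0<\epsilon\le\frac12$, \eqref{limlog} gives
\[
\iint_{Q\cap\{0<W^\lambda<\epsilon\}}|DW^\lambda|^p\le C\epsilon^2\log(1/\epsilon).
\]
We multiply by $2/\epsilon$, sum over $\epsilon=2^{-i}$, and use the $L^p$ bound for $DW^\lambda$ on the set where $W^\lambda\ge\frac12$. The result is
\begin{equation}\label{grad}
\iint_{Q\cap\{W^\lambda>0\}}\frac{|DW^\lambda|^p}{W^\lambda}\le C\qquad\text{for all }\lambda\in J.
\end{equation}

We do not know that $V_\lambda$ increases strictly with $\lambda$ at each point. But \eqref{nosign} allows us to integrate in time, and this produces strict monotonicity. Put $\varphi(t)=t^{\frac1{p-2}-1}$ and
\[
Z(x,\lambda)=\int_{t_1}^{t_2}W^\lambda(x,t)\varphi(t)\,dt,\qquad x\in B_2,\quad\lambda\in J.
\]
A change of variables shows that
\[
\int_{t_1}^{t_2}V_\lambda(x,t)\varphi(t)\,dt=\int_{\lambda^{p-2}t_1}^{\lambda^{p-2}t_2}V(x,s)\varphi(s)\,ds,
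\]
and hence
\[
-\partial_\lambda Z=(p-2)\Big(t_2^{\frac1{p-2}}V(x,\lambda^{p-2}t_2)-t_1^{\frac1{p-2}}V(x,\lambda^{p-2}t_1)\Big).
\]
By \eqref{pos2} we can fix $t_2>t_0$ so that the first term in the parentheses has a positive lower bound on $B_2\times J$. By \eqref{L1} and \eqref{sup}, we have $V\le Ct^{-N/\kappa}$ on $B_2$ for small $t$. Since $N/\kappa<1/(p-2)$, we can then fix $t_1<t_0$ so that
\begin{equation}\label{mono}
\partial_\lambda Z\le-c_1<0\qquad\text{on }B_2\times J.
\end{equation}

At a point where $Z(x,\lambda)>0$, \eqref{nosign} shows that $W^\lambda(x,\cdot)\ge0$. H\"older's inequality, followed by Jensen's inequality for the concave function $s^{1/(p-1)}$, gives for almost every such $x$
\begin{align*}
|DZ|^p&\le\Big(\int_{\{W^\lambda>0\}}\frac{|DW^\lambda|^p}{W^\lambda}\varphi\,dt\Big)\Big(\int(W^\lambda)^{\frac1{p-1}}\varphi\,dt\Big)^{p-1}\\
&\le CZ\int_{\{W^\lambda>0\}}\frac{|DW^\lambda|^p}{W^\lambda}\,dt,
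\end{align*}
all integrals being over $t_1<t<t_2$. From \eqref{grad} we conclude that
\begin{equation}\label{Zint}
\iint_{\{Z>0\}}\frac{|DZ|^p}Z\,dx\,d\lambda<\infty .
\end{equation}

Finally, we define
\[
\Lambda(x)=\int_J\one_{\{Z(x,\lambda)>0\}}\,d\lambda,\qquad\Lambda_\epsilon(x)=\int_J\min\Big\{\frac{Z_+(x,\lambda)}\epsilon,1\Big\}\,d\lambda,
\]
and $S_\epsilon=\{(x,\lambda):0<Z<\epsilon\}$. By \eqref{mono}, $|S_\epsilon|\le|B_2|\epsilon/c_1$. Hence, by \eqref{Zint},
\[
\int_{B_2}|D\Lambda_\epsilon|\,dx\le\frac1\epsilon\iint_{S_\epsilon}|DZ|\le\Big(\iint_{S_\epsilon}\frac{|DZ|^p}Z\Big)^{\frac1p}\Big(\frac{|S_\epsilon|}\epsilon\Big)^{\frac{p-1}p}\to0
\]
as $\epsilon\to0$. Since $\Lambda_\epsilon\to\Lambda$ boundedly, $\Lambda$ is almost everywhere equal to a constant on $B_2$.

On the other hand, \eqref{both} at $t=t_0$ and \eqref{nosign} show that the continuous function $Z(\cdot,1)$ takes both signs in $B_2$. By \eqref{mono}, $\Lambda>\frac12$ where $Z(\cdot,1)>0$, and $\Lambda<\frac12$ where $Z(\cdot,1)<0$. This contradiction completes the proof of the Main Lemma.\qed

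\subsection{Proof of the comparison lemma}
If $p<2$, we let $\rho\to\infty$ in Proposition~\ref{P:L1}. Since $\sigma^+=0$ and $\kappa>0$, this gives $w_+=0$.

Let $p>2$ and $T'<T$. We begin with the growth of the solutions. Take $L$ and $\vartheta$ from Proposition~\ref{P:WH}, fix $\tau>0$ with $T'+L\tau<T$, and put $\alpha_\rho=(\vartheta\rho^p/\tau)^{1/(p-2)}$. If $\int_{B_\rho}u(x,t)\,dx>\alpha_\rho\rho^N$ for some $t<T'$, then $u(0,t+\tau)\ge\alpha_\rho/\gamma$. This is impossible for large $\rho$, because $u(0,\cdot)$ is bounded on $[\tau,T'+\tau]$. The same holds for $v$, so there is an $M$ with
\begin{equation}\label{growth}
\sup_{0<t<T'}\int_{B_\rho}(u+v)\,dx\le M\rho^d\qquad\text{for all }\rho\ge1 .
\end{equation}
Put $t_*=4^{-\kappa}M^{2-p}$. It suffices to prove that $u\le v$ for $t<\min\{t_*,T'\}$, since the argument can then be repeated from a later time with the same $M$. We restrict $t$ to this range. With $R=R(x)=(1+|x|^2)^{1/2}$, the estimates \eqref{growth} and \eqref{sup} give
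\begin{equation}\label{h}
u,v\le h(x,t):=C_*\,t^{-N/\kappa}R^{p/(p-2)}
\end{equation}
for some constant $C_*$. From \eqref{mass}, \eqref{fluxs}, and $\sigma^+=0$, we also have
\begin{equation}\label{rate}
\int_{B_\rho}w_+(x,t)\,dx\le C\rho^dt^\theta\qquad\text{for }\rho\ge1.
\end{equation}

Fix $q\in(1,2)$ such that $\theta_1=\theta-(q-1)N/\kappa>0$, and let
\[
\Phi(s)=s_+^3(1+s_+)^{q-3}.
\]
This is a $C^2$ function with $\Phi(s)\le s_+^q$. For $s>0$ and $y=s/(1+s)$, differentiation gives $0<s\Phi'/\Phi\le3$ and $s^2\Phi''/\Phi\ge(q-1)y+2(1-y)^2$. Hence
\begin{equation}\label{Phi}
(\Phi')^2\le C\Phi\Phi''.
\end{equation}
For a large $n$ and a small $\epsilon\in(0,1)$, we set $\psi_0=R^{-n}$, $\psi_1=\epsilon\psi_0/h^2$, and
\[
Y(t)=\int_{\R^N}\Phi(w)\left(\psi_0+\psi_1(u^2+v^2)\right)dx .
\]
The terms $u^2$ and $v^2$ will take the place of a gradient bound. By \eqref{h} and the standard energy inequality, $\iint H^p$ over $B_\rho$ and a compact time interval grows at most like a fixed power of $\rho$. So we may fix $n$ such that all the integrals below converge, and such that \eqref{chain} can be used with the weights $\psi_0$ and $\psi_1$. We obtain
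\begin{align*}
Y'={}&-\int F\cdot D\left[\Phi'(w)(\psi_0+\psi_1(u^2+v^2))\right]-2\int\A_u\cdot D[u\Phi(w)\psi_1]\\
&-2\int\A_v\cdot D[v\Phi(w)\psi_1]+\int\Phi(w)(u^2+v^2)\,\partial_t\psi_1 .
\end{align*}
Put $G_1=\psi_0\Phi''H^{p-2}|Dw|^2$ and $G_2=\psi_1\Phi H^p$. We use \eqref{F}, \eqref{h}, $|D\psi_i|\le C\psi_i/R$, and $\partial_t\psi_1=2N\psi_1/(\kappa t)$ to find
\[
Y'\le-\frac1\gamma\int(G_1+G_2)+C\int(I_1+I_2+I_3)+\frac{4N\epsilon}{\kappa t}Y,
\]
where $C$ is independent of $\epsilon$ and
\[
I_1=\psi_1h\Phi'H^{p-1}|Dw|,\qquad I_2=\frac{\psi_0\Phi'H^{p-2}|Dw|}R,\qquad I_3=\frac{\psi_1h\Phi H^{p-1}}R .
\]
By \eqref{Phi}, $I_1\le C\sqrt{\epsilon G_1G_2}$, so $I_1$ can be absorbed if $\epsilon$ is small. We fix such an $\epsilon$, requiring also that $4N\epsilon/\kappa\le\theta_1/2$. For any $\delta>0$, \eqref{Phi} and Young's inequality give
\begin{gather*}
I_2\le\delta G_1+C_\delta\psi_0\Phi H^{p-2}R^{-2}\le\delta(G_1+G_2)+C_\delta'\psi_0\Phi h^{p-2}R^{-p},\\
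I_3\le\delta G_2+C_\delta\psi_0\Phi h^{p-2}R^{-p}.
\end{gather*}
Since $h^{p-2}R^{-p}=Ct^{-N(p-2)/\kappa}$, a small choice of $\delta$ leads to
\[
Y'\le\Big(\frac{\theta_1}{2t}+Ct^{-N(p-2)/\kappa}\Big)Y .
\]
The second coefficient is integrable at $t=0$, so $Y(t)\le C(t/s)^{\theta_1/2}Y(s)$ for $0<s<t$. But \eqref{h} and \eqref{rate}, summed over dyadic shells, give
\[
Y(s)\le3\int\psi_0h^{q-1}w_+\,dx\le Cs^{\theta_1}
\]
when $n$ is large enough. Letting $s\to0$, we conclude that $Y=0$, that is, $u\le v$.\qed

\section{Proofs of the auxiliary results}\label{S4}

Nothing in this section uses \eqref{hom}.

\subsection{The local mass estimates}
The next two propositions are versions, for measurable coefficients, of estimates of DiBenedetto and Herrero \cite{DH1,DH2}.

\begin{proposition}\label{P:flux}
There is a $\theta=\theta(N,p)\in(0,1)$ with the following property. Let $0<r<r'$ and $0<\tau\le1$, and let $u$ be a nonnegative solution in $B_{r'}\times(0,\tau)$ with $\sup_t\int_{B_{r'}}u\,dx\le M$. Then
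\[
\int_0^\tau\!\!\int_{B_r}\left(u^{p-1}+|Du|^{p-1}\right)dx\,dt\le C\tau^\theta,
\]
where $C$ depends only on $M$, $r$, $r'$, and the data.
\end{proposition}

\begin{proof}
Fix $0<\alpha<\min\{1,p/N\}$ and $0<\delta<\alpha/p$. Then
\[
b:=(1+\delta)(p-1)<s:=p-1-\delta+\alpha .
\]
Choose $q>p$ with $q-p\ge qb/s$, and a function $\zeta\in C_c^\infty(B_{r'})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_r$. Integrating over a compact subinterval of $(0,\tau)$, we put
\[
X_1=\iint\frac{\zeta^q|Du|^p}{(1+u)^{1+\delta}},\qquad X_2=\iint\zeta^q(1+u)^s,\qquad X_3=\iint\zeta^{q-p}(1+u)^b .
\]
These quantities are finite. By \eqref{chain} with $\Theta=(1+u)^{1-\delta}$, we have $X_1\le C+C\iint\zeta^{q-1}|Du|^{p-1}$, so Young's inequality gives $X_1\le C(1+X_3)$.

Let $z=\zeta^{q/p}(1+u)^{(p-1-\delta)/p}$. At each time, the inequalities of H\"older and Sobolev give
\[
\int(1+u)^\alpha z^p\,dx\le\Big(\int_{B_{r'}}(1+u)\,dx\Big)^\alpha\|z\|^p_{L^{p/(1-\alpha)}}\le C\int|Dz|^p\,dx .
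\]
Therefore $X_2\le C(X_1+X_3)\le C(1+X_3)$. By the choice of $q$, $X_3\le\epsilon X_2+C_\epsilon$ for every $\epsilon>0$. Hence $X_1+X_2\le C$, uniformly in the subinterval. On $B_r\times(0,\tau)$, H\"older's inequality now gives $\iint(1+u)^b\le C\tau^{1-b/s}$ and
\[
\iint|Du|^{p-1}\le CX_1^{\frac{p-1}p}\Big(\iint(1+u)^b\Big)^{\frac1p}.
\]
We may take $\theta=(1-b/s)/p$.
\end{proof}

For $p>2$, we apply this proposition after the scaling \eqref{scale} with $r=\rho$ and $h=M\rho^{p/(p-2)}$. If $\sup_{0<t<\tau}\int_{B_{4\rho}}u\,dx\le M(4\rho)^d$ and $M^{p-2}\tau\le1$, we obtain
\begin{equation}\label{fluxs}
\frac1\rho\int_0^\tau\!\!\int_{B_{2\rho}}|Du|^{p-1}\,dx\,dt\le\gamma M\rho^d(M^{p-2}\tau)^\theta .
\end{equation}

\begin{proposition}\label{P:L1}
Let $p<2$, and let $u$ and $v$ be nonnegative solutions in $B_{2\rho}\times(0,\tau)$ which have initial traces. Then
\[
\sup_{0<t<\tau}\int_{B_\rho}w_+\,dx\le\gamma\sigma^+(B_{2\rho})+\gamma\left(\tau\rho^{-\kappa}\right)^{\frac1{2-p}}.
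\]
\end{proposition}

\begin{proof}
By \eqref{scale} we may take $\rho=\tau=1$. Choose $\delta>0$ with $b=(1+\delta)(p-1)<1$, then $q$ with $q-p\ge qb$, and a cutoff function $\zeta$ supported in $B_2$ and equal to $1$ on $B_1$. Define $\Gamma$ by $\Gamma(0)=0$ and $\Gamma'(s)=1-(1+s)^{-\delta}$. Then $\Gamma(s)\le s\le1+\gamma\Gamma(s)$. Since $p<2$, \eqref{F} gives $|F|\le C_1|Dw|^{p-1}$, and hence $|F|^{p/(p-1)}\le\gamma F\cdot Dw$. By \eqref{Kato} with $\omega=1$ and Young's inequality,
\[
\frac d{dt}\int\zeta^q\Gamma(w_+)\,dx\le\gamma\int\zeta^{q-p}(1+w_+)^b\,dx\le\gamma+\gamma\int\zeta^q\Gamma(w_+)\,dx .
\]
The conclusion follows from Gronwall's inequality.
\end{proof}

\subsection{The logarithmic estimates}

\begin{proposition}\label{P:log}
Let $p>2$, and let $u$ and $v$ be solutions in $E_T$. For $\zeta\in C^1_c(E)$, $\epsilon>0$, and $0<t_1<t_2<T$,
\begin{align*}
\frac{C_0}2\int_{t_1}^{t_2}\!\!\int\zeta^2\frac{|Dw_+|^p}{(w_++\epsilon)^2}\le{}&\Big[\int\zeta^2\log\Big(1+\frac{w_+}\epsilon\Big)dx\Big]_{t_1}^{t_2}\\
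&+\gamma\int_{t_1}^{t_2}\!\!\int H^{p-2}|D\zeta|^2+\frac1\epsilon\iint_{E\times(t_1,t_2)}\zeta^2\,d\D .
\end{align*}
\end{proposition}

\begin{proof}
Use \eqref{Kato} with $\zeta^2$ in place of $\zeta$, with $\omega=1$, and with $\Gamma(s)=\log(1+s/\epsilon)$. By \eqref{F}, on the set $\{w>0\}$ we have
\[
\frac{2|\zeta||F||D\zeta|}{w+\epsilon}\le\frac{C_0}2\zeta^2\frac{H^{p-2}|Dw|^2}{(w+\epsilon)^2}+\gamma H^{p-2}|D\zeta|^2
\]
and $F\cdot Dw\ge C_0H^{p-2}|Dw|^2\ge C_0|Dw|^p$.
\end{proof}

When $p<2$, the integral of $H^{p-2}|D\zeta|^2$ may be infinite. It becomes finite if the cutoff is a function of $u$, and this is the idea of the next estimate. For $s\ge0$ and $0<\epsilon\le\frac12$, put
\begin{equation}\label{phil}
\phi(s)=\frac{s^2}{1+s^2},\qquad\ell_\epsilon(s)=\log\Big(1+\frac s\epsilon\Big)-\log(1+s).
\end{equation}

\begin{proposition}\label{P:wlog}
Let $u$ and $v$ be nonnegative solutions in $E_T$ which have initial traces. Let $\eta\in C_c^\infty(E)$ be nonnegative, and let $T'<T$. There is a constant $C$, independent of $h$ and $\epsilon$, with the following properties.
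\begin{enumerate}
\item[(a)] For all $h>0$,
\[
\frac1h\int_0^{T'}\!\!\int\eta\left(\frac{|Du|^p}{(1+u/h)^2}+\frac{|Dv|^p}{(1+v/h)^2}\right)dx\,dt\le C.
\]
\item[(b)] For each $\epsilon\in(0,\frac12]$ there is a $\delta=\delta(\epsilon)\in(0,T')$ such that, for all $h>0$,
\[
\int_0^{\delta}\!\!\int\eta\,h\,\phi(u/h)\,H^{p-2}\,|D\ell_\epsilon(w_+/h)|^2\,dx\,dt\le C\log(1/\epsilon).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), we use \eqref{chain} with $\Theta=h\log(1+u/h)$. Since $0\le\Theta\le u$ and $0\le\Theta_u\le1$,
\[
\frac{C_0}h\int_0^{T'}\!\!\int\frac{\eta|Du|^p}{(1+u/h)^2}\le\int\eta\,u(x,T')\,dx+C_1\int_0^{T'}\!\!\int|Du|^{p-1}|D\eta| .
\]
The right side is finite by \eqref{finite} and does not depend on $h$. The same argument applies to $v$.

For (b), we use \eqref{Kato} with $\zeta=\eta$, $\omega(u)=h\phi(u/h)$, $\Gamma(s)=\ell_\epsilon(s/h)$, and $t_2=\delta$. Direct calculation gives
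\begin{gather*}
0\le\omega\le\min\{h,u\},\qquad|\omega'|\le1,\qquad|\omega''|+\frac{(\omega')^2}\omega\le\frac\gamma{h(1+u/h)^2},\\
0\le\Gamma\le\log(1/\epsilon),\qquad0\le\Gamma'\le\frac1{\epsilon h},\qquad-\Gamma''\ge(\Gamma')^2 .
\end{gather*}
Thus, on $\{w>0\}$,
\[
-\omega\Gamma''F\cdot Dw\ge C_0P,\qquad\text{where }P=\omega(\Gamma')^2H^{p-2}|Dw|^2,
\]
and $\eta P$ is the integrand in (b). The mixed terms in \eqref{Kato} satisfy
\[
|\omega'\Gamma'(\A_u\cdot Dw+F\cdot Du)|\le2C_1|\omega'|\Gamma'H^{p-1}|Dw|\le\frac{C_0}2P+\frac{\gamma H^p}{h(1+u/h)^2}.
\]
Since $v<u$ on $\{w>0\}$, part (a) bounds the integral of $\eta$ times the last term over this set. It also bounds the term with $\omega''$ by $C\log(1/\epsilon)$. By \eqref{finite}, the same bound holds for the term with $\omega'\Gamma\A_u\cdot D\eta$ and for $\int\eta\omega\Gamma\,dx$ at time $t_2$. The corresponding integral at time $t_1$ has a favorable sign. Letting $t_1\to0$, we obtain
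\[
\frac{C_0}2\int_0^\delta\!\!\int_{\{w>0\}}\eta P\le C\log(1/\epsilon)+\frac1\epsilon\Big(C_1\int_0^\delta\!\!\int H^{p-1}|D\eta|+\iint_{E\times(0,\delta)}\eta\,d\D\Big).
\]
The quantity in parentheses is independent of $h$, and by \eqref{finite} it tends to zero with $\delta$. We choose $\delta(\epsilon)$ so that it is at most $\epsilon$.
\end{proof}

\subsection{Boundedness, H\"older continuity, and positivity}

\begin{proposition}\label{P:Holder}
Let $u$ be a nonnegative solution in $B_{r'}\times(0,S)$ with $\sup_t\int_{B_{r'}}u\,dx\le M$. Let $r<r'$ and $0<\tau<S$. Then, on $B_r\times(\tau,S)$, the supremum of $u$, a H\"older norm of $u$, and $\iint|Du|^p$ are bounded in terms of $M$, $r$, $r'$, $\tau$, $S$, and the data. The H\"older exponent depends only on the data.
\end{proposition}

\begin{proof}
The local supremum of $u$ is controlled by $\iint u^{p-1}$ if $p>2$, and by $\iint u$ if $2N/(N+1)<p<2$. These are Theorems 4.1 and 5.1 in Chapter V of \cite{DB}. The first integral is bounded by Proposition~\ref{P:flux}, and the second by hypothesis. The H\"older estimate for bounded solutions is Theorem 1.1 in Chapters III and IV of \cite{DB}, or Theorem 2.5 of \cite{HL} with $g(s)=s^{p-1}$. The gradient bound follows from \eqref{chain} with $\Theta=u^2$.
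\end{proof}

We apply this proposition after the scaling \eqref{scale} with $h=(M^pt^{-N})^{1/\kappa}$ and $r=(M^{p-2}t)^{1/\kappa}$. For a nonnegative solution in a cylinder containing $B_{2r}(x)\times(0,t]$, we find that
\begin{equation}\label{sup}
\sup_{0<s<t}\int_{B_{2r}(x)}u(y,s)\,dy\le M\qquad\text{implies}\qquad u(x,t)\le\gamma M^{p/\kappa}t^{-N/\kappa}.
\end{equation}

\begin{proposition}\label{P:WH}
There are constants $\vartheta>0$ and $L>1$, determined by the data, with the following property. Let $\alpha,r>0$ and $\tau=\vartheta\alpha^{2-p}r^p$, and let $u$ be a nonnegative solution in a neighborhood of $\bar B_{Lr}\times[t_1,t_1+L\tau]$. If $\int_{B_r}u(x,t_1)\,dx>\alpha r^N$, then $u(\cdot,t_1+\tau)\ge\alpha/\gamma$ on $B_r$.
\end{proposition}

\begin{proof}
This is the weak Harnack inequality for supersolutions, which is Theorem 1.1 of \cite{Ku} for $p>2$ and Proposition 3.1 of \cite{GLL} for $2N/(N+1)<p<2$. We apply it to the supersolution $\min\{u,k\}$, choosing $k$ so that the mean value at time $t_1$ over the ball in \cite{Ku}, or the cube in \cite{GLL}, is a fixed multiple of $\alpha$. For $p>2$, a large $L$ makes the additive term in that inequality smaller than half of this mean value. The cited results hold for almost every initial time. Using rational values of $k$ and the continuity of $u$, we obtain the assertion for every $t_1$.
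\end{proof}

\subsection{Differentiation of measures}
Finally, we recall two consequences of Besicovitch's covering theorem (see Chapter 2 of \cite{Ma}).

\begin{proposition}\label{P:diff}
Let $m$ and $\pi$ be nonnegative Radon measures on $\R^N$. The limit of $\pi(\bar B_r(x))/m(\bar B_r(x))$ as $r\to0$ exists and is finite for $m$-almost every $x$, and it is the density of the absolutely continuous part of $\pi$ with respect to $m$. Moreover, for every $L>0$,
\[
m\Big(\Big\{x:\ \sup_{r>0}\frac{\pi(\bar B_r(x))}{m(\bar B_r(x))}>L\Big\}\Big)\le\frac{C(N)}L\,\pi(\R^N).
\]
\end{proposition}

\end{document}
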